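# Legendrian surgeries and the slice–Bennequin inequality in arbitrary tight contact 3-manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** Wu distinguished Legendrian surgeries on different stabilizations of a Legendrian link when the ambient contact manifold is weakly fillable or has non-zero Ozsváth–Szabó invariant. We prove a sharper statement for every closed tight contact 3-manifold, and show that it fails for every overtwisted one. More generally, we extend the Lisca–Matić theorem and the relative adjunction inequality to all Stein cobordisms with tight concave end. The product cobordism gives the conjecture of Hedden and Raoux that tightness is equivalent to the slice–Bennequin inequality.

## 1. Introduction

Contact 3-manifolds are closed unless stated otherwise. Contact structures are positive and cooriented, knots are oriented, and $S_\pm$ denotes stabilization.

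Let $L=K^1\cup\dots\cup K^m$ be a Legendrian link in a connected contact manifold $(M,\xi)$. Fix integers $0\le p_i^j\le s^j$ for $i=1,2$. Let $L_i$ be the link with components $S_+^{p_i^j}S_-^{s^j-p_i^j}K^j$. Legendrian surgeries on $L_1$ and $L_2$ give contact structures $\xi_1,\xi_2$ on the same 3-manifold.

### Previous results

Wu [Wu, Theorem 1.4] proved that if $\xi_1$ and $\xi_2$ are isotopic, then
$$2(p_1^j-p_2^j)\in\{\langle\zeta,[K^j]\rangle:\zeta\in H^1(X;\mathbb Z)\}\quad\text{for each }j.$$
Here either $X$ is a weak filling of $(M,\xi)$, or $X=M$ and $c^+(\xi)\neq0$.

This belongs to a line of results saying that isotopic contact boundaries force isomorphic $\mathrm{Spin}^c$ structures. For fillings, they are due to Lisca–Matić [LM], Kronheimer–Mrowka [KM] and Plamenevskaya [Pl]. For Stein cobordisms, the strongest versions I know assume that the concave end has non-zero contact invariant, possibly with twisted coefficients. See Simone [Si] and the naturality theorems in [GV, HT].

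Similarly, Rudolph's slice–Bennequin inequality [Ru] was extended by Mrowka–Rollin [MR] and Hedden–Raoux [HR] under non-vanishing hypotheses on monopole or Heegaard Floer invariants. Hedden and Raoux conjectured that it holds in $M\times[0,1]$ for every tight $(M,\xi)$ [HR, Conjecture 1].

These hypotheses exclude many tight contact structures. For example, Giroux torsion along a separating torus kills even the twisted contact invariant and obstructs weak fillability [GH].

### New results

**Theorem 1.** *Let $(M,\xi)$ be tight. If $\xi_1$ and $\xi_2$ are isotopic, there is a single class $h\in H^1(M;\mathbb Z)$ with*
$$p_1^j-p_2^j=\langle h,[K^j]\rangle\ \text{ for all } j,\qquad h\smile c_1(\xi)=0 .$$
*If $X$ is a weak filling of $(M,\xi)$, then $h$ can be chosen to extend over $X$.*

*Conversely, every overtwisted $(M,\xi)$ contains a Legendrian knot for which this conclusion fails.*

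Theorem 1 contains both parts of Wu's theorem. The main improvement is that the only hypothesis is tightness, which is also necessary. The removal of the factor 2 and the use of one class $h$ for all components are easier refinements.

By a *Stein cobordism* from $(M,\xi)$ to $(Y,\eta)$ we mean one built from a piece $M\times[0,1]$ of the symplectization by attaching Weinstein handles.

**Theorem 2.** *Let a compact oriented cobordism $W$ from $M$ to $Y$ carry two Stein cobordism structures $J_1,J_2$. Suppose that they induce isotopic contact structures on $Y$, and that at least one induces a tight contact structure on $M$. Then the $\mathrm{Spin}^c$ structures of $J_1$ and $J_2$ are isomorphic.*

Call a surface $F$ in a Stein cobordism $W$ *admissible* if it is compact, oriented, smoothly and properly embedded, has no closed components, and has Legendrian boundary in $(Y,\eta)$. The line bundle $\det_{\mathbb C}TW$ restricts to $\eta$ on $Y$. As in [MR], define:

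- $tb(F)$, the Euler number of the normal bundle of $F$ relative to the contact framing of $\partial F$;
- $rot(F)$, the Euler number of $\det_{\mathbb C}TW|_F$ relative to the tangent field of $\partial F$.

**Theorem 3.** *If $W$ is a Stein cobordism whose concave end is tight, then every admissible surface $F\subset W$ satisfies*
$$tb(F)+|rot(F)|\le-\chi(F).$$

In $M\times[0,1]$ these are the classical invariants of $\partial F$, and a pushed-in overtwisted disk violates the inequality. This gives the following.

**Corollary 4 (the Hedden–Raoux conjecture).** *A contact manifold $(M,\xi)$ is tight if and only if $tb(\partial F)+|rot_{[F]}(\partial F)|\le-\chi(F)$ for every admissible $F\subset M\times[0,1]$.*

There is also a consequence for knots in the standard sphere.

**Corollary 5.** *If contact $(+1)$-surgery on a Legendrian knot $K\subset(S^3,\xi_{std})$ is tight, then $rot(K)=0$ and $K$ maximizes $tb$ in its smooth knot type.*

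### Method

We use Wand's theorem in place of a contact invariant of $M$. Connected sum with a suitable knot in an overtwisted sphere, followed by Legendrian surgery, gives a test for how often a knot can be destabilized (§§3–4). This test proves Theorem 3 for ribbon surfaces (§5). A covering argument then removes the ribbon hypothesis (§6).

The test knots were suggested by the "diamonds" in the classification of non-loose torus knots by Etnyre, Min and Mukherjee [EMM]. We prove what we need about them directly. The use of stabilization to make a ribbon surface compatible with symplectic handles is in the spirit of Etnyre–Leverson [EL].

## 2. Tools

Write $K(\pm1)$ for the contact manifold obtained by contact $(\pm1)$-surgery on $K$, so $K(-1)$ is Legendrian surgery. A knot is *loose* if its complement is overtwisted. We use the following known results.

**(W)** Legendrian surgery on a closed tight contact 3-manifold is tight [Wa].

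**(C)** A contact connected sum of tight manifolds is tight. A tight structure on a smooth connected sum is isotopic to a connected sum of tight structures. The manifold $\#^k(S^1\times S^2)$, $k\geq 0$, has a unique tight structure up to isotopy, and it is Stein fillable [Co, El2].

**(FT)** In any contact 3-manifold, not necessarily closed, smoothly isotopic Legendrian knots become Legendrian isotopic after suitable stabilizations [FT], [DG2, §4].

**(S)** A solid torus with convex boundary and two longitudinal dividing curves has a unique tight structure [Ho]. Gluing in this solid torus defines $K(\pm1)$. A contact $(+1)$-surgery is undone by Legendrian surgery on the core of the new solid torus [DG1]. Contact $(+1)$-surgery on a $tb=-1$ unknot in a Darboux ball has the same effect as attaching a Weinstein 1-handle [DGS].

**(#)** The Legendrian connected sum $K\#K'\subset Y\#Y'$ [EH] is formed using Darboux balls that meet the knots in standard arcs. The construction is local, so it makes sense in overtwisted manifolds too. It is associative, and $tb(K\#K')=tb(K)+tb(K')+1$. Since a stabilization can be slid along a knot,
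$$(S_\pm K)\#K'\cong K\#(S_\pm K').$$

Floer homology enters only through the next lemma. It adapts an argument of Lisca and Stipsicz [LS, Proposition 2.1 and §3] to $b_1>0$.

**Lemma 2.1.** *Let $Z=\#^k(S^1\times S^2)$ have its tight structure. Let $K\subset Z$ be a Legendrian knot with a Seifert surface of genus $G\ge1$ and $tb(K)=2G-1$. Then $K(+1)$ is tight.*

*Proof.* Use $\mathbb Z/2$ coefficients. There is an exact triangle
$$\widehat{HF}(-Z)\to\widehat{HF}(-Z_{2G}(K))\to\widehat{HF}(-Z_{2G-1}(K))\xrightarrow{\Phi_V}\widehat{HF}(-Z).$$
The first map sends the non-zero contact invariant of $Z$ to that of $K(+1)$; see [LS, §2]. It therefore suffices to show that $\Phi_V=\sum_{\mathfrak t}\Phi_{V,\mathfrak t}$ vanishes.

The cobordism $V$ is the trace of $(2G-1)$-surgery on $K$, turned upside down. It contains a closed surface $S$ of genus $G$ and square $2G-1$. Consider the Laurent polynomial
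$$P(z)=\sum_{\mathfrak t}\Phi_{V,\mathfrak t}\,z^{\langle c_1(\mathfrak t),S\rangle}.$$
Blow up $2G-1$ points of $S$, obtaining a surface $\hat S\subset\hat V$ of square zero. By the blow-up formula [OS2, Theorem 3.7], the corresponding polynomial for $(\hat V,\hat S)$ is
$$\hat P(z)=(z+z^{-1})^{2G-1}P(z).$$

Join $\hat S$ to the incoming end by an arc, and cut $\hat V$ along the boundary of a neighbourhood of the union of that end, the arc and $\hat S$. The cut is $(-Z_{2G-1}(K))\#(S^1\times\hat S)$. By the composition law [OS2, Theorem 3.4], the coefficient of $z^j$ in $\hat P$ factors through the part of $\widehat{HF}$ of the cut on which $\langle c_1,\hat S\rangle=j$. By the adjunction inequality [OS1, Theorem 7.1], this part vanishes for $|j|>2G-2$.

If $P\ne0$, the highest and lowest exponents of $\hat P$ differ by at least $4G-2$, a contradiction. Hence $\Phi_V=P(1)=0$. ∎

## 3. Test knots in an overtwisted sphere

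**Proposition 3.1.** *There is a contact 3-sphere $\mathbb S$ containing Legendrian knots $U$ and $R_\ell$, $\ell\ge2$, with the following properties.*

1. *$(K\#U)(-1)\cong K(+1)$ for every Legendrian knot $K$ in any contact manifold.*
2. *$S_+^{\ell+1}R_\ell$ is loose.*
3. *$S_+^{\ell}S_-^{\ell-1}R_\ell\cong T_\ell\#U$, where $T_\ell\subset(S^3,\xi_{std})$ is a Legendrian positive $(\ell,\ell+1)$-torus knot with $tb(T_\ell)=2g(T_\ell)-1$.*

### The model

Take $(\mathbb R/\mathbb Z)^2\times[0,3\pi/2]$ with coordinates $(x,y,\varphi)$ and the form
$$\alpha=\sin\varphi\,dx-\cos\varphi\,dy .$$
Collapse the $x$-circles at $\varphi=0$ and the $y$-circles at $\varphi=3\pi/2$. Use radial coordinates $r=\sqrt\varphi$ and $r=\sqrt{3\pi/2-\varphi}$ near the two resulting core circles. Then $\alpha$ is a smooth contact form on the quotient 3-sphere $\mathbb S$. The set
$$D=\{y=\tfrac12,\ 0\le\varphi\le\pi\}$$
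is an overtwisted disk.

We call $\varphi$ the *level*. A Legendrian curve missing the core circles has a front in the $(x,y)$-torus, with tangent line spanned by $u_\varphi=(\cos\varphi,\sin\varphi)$.

Put $p=\ell$, $q=\ell+1$ and $c=(\frac12,\frac12)$. Define two Legendrian knots by their fronts:

- $U$ is the closed straight line through $c$ with direction $(-1,1)$, at level $3\pi/4$.
- $R=R_\ell$ is the closed straight line through $c$ with direction $(-p,q)$, at the corresponding level in $(\pi/2,\pi)$.

We have $\alpha\wedge d\alpha=-dx\wedge dy\wedge d\varphi$. Thus $(r,-2\pi x,y)$ are positively oriented cylindrical coordinates near $\varphi=0$, and $R$ is a positive $(p,q)$-torus knot. The knot $U$ is an unknot. The contact framings are the torus framings, so
$$tb(U)=1,\qquad tb(R)=pq.$$

### Proof of (1)

The knot $U$ is the familiar non-loose unknot of [EF]. To see that its exterior is tight, note that translation in the direction $(-1,1)$ is a free contact circle action on $\mathbb S$. Its Legendrian orbits are exactly those at level $3\pi/4$. The exterior of an invariant standard neighbourhood of $U$ is therefore $D^2\times S^1$ with an invariant contact structure whose dividing set on $D^2$ is one arc. This is tight by Giroux's criterion [Gi].

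Consequently $U(-1)$ is $S^1\times S^2$, written as a union of two tight solid tori with two longitudinal dividing curves. The tight $S^1\times S^2$ has such a splitting. By the uniqueness in (S), $U(-1)$ is tight.

Now let $N$ be a standard neighbourhood of any Legendrian knot $K$. Form the sum with $(\mathbb S,U)$ inside $N$, and do Legendrian surgery on $K\#U$. This replaces $N$ by a contact manifold $N'$ that does not depend on $K$.

Smoothly, $K\#U$ is the core of $N$, and its contact framing is that of $K$ plus 2. So $N'$ is the solid torus of $(+1)$-surgery relative to the contact framing of $K$. Taking $K$ to be the standard unknot in $S^3$ embeds $N'$ in $U(-1)$. Thus $N'$ is tight, and (1) follows from (S). ∎

### Zigzags

We use two ways of inserting a small zigzag into the front of $R$.

- An *upper zigzag* has two horizontal cusps, and $y$ remains monotone along it. The level passes through $\pi$ at the cusps and lies in $(\pi,3\pi/2)$ on the middle branch.
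- A *lower zigzag* has two vertical cusps, and $x$ remains monotone along it. The level passes through $\pi/2$ at the cusps and lies in $(0,\pi/2)$ on the middle branch.

These are ordinary stabilizations in the standard front charts $\pi/2<\varphi<3\pi/2$ and $0<\varphi<\pi$, respectively. Relative to the frame $(u_\varphi,\partial_\varphi)$ of the contact planes, the tangent vector turns once in each case, in opposite senses. So the two stabilizations have opposite signs.

Orient $R$ so that upper zigzags are positive. Orient $U$ in the corresponding direction; this choice does not depend on $\ell$.

### Proof of (2)

The front of $R$ crosses the circle $\{y=\frac12\}$ exactly $q$ times. At each crossing insert an upper zigzag, so that the crossing occurs on its middle branch. All crossings now have level greater than $\pi$. The resulting knot $S_+^qR$ misses $D$. ∎

### Proof of (3)

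Insert upper zigzags in the same way at the $q-1$ crossings with $\{y=\frac12\}$ other than $c$. Insert lower zigzags at the $p-1$ crossings with $\{x=\frac12\}$ other than $c$, again with the crossings on the middle branches. Call the result $R'=S_+^{q-1}S_-^{p-1}R$.

Let $A=\{(0,0)\}\times[0,3\pi/2]$. This is an embedded Legendrian arc in $\mathbb S$, and it crosses $U$ at one point.

*Claim. Given any neighbourhood of $A$, the knot $R'$ is Legendrian isotopic to a knot that coincides with $U$ outside that neighbourhood.*

For small $\varepsilon>0$ put
$$I=\{|x-\tfrac12|\le p\varepsilon\},\qquad I'=\{|y-\tfrac12|\le q\varepsilon\}.$$
Choose orientation-preserving circle diffeomorphisms $f$ and $g$ that map $I$ and $I'$, respectively, affinely onto $[\varepsilon,1-\varepsilon]$. Arrange that their derivatives are at most 1 outside the concentric intervals of twice the length.

The map $(x,y)\mapsto(f(x),g(y))$ lifts to a contactomorphism $\Psi$ of $\{0<\varphi<3\pi/2\}$. It preserves the quadrant of $\varphi$ and acts by
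$$\tan\varphi\longmapsto\frac{g'(y)}{f'(x)}\tan\varphi .$$
Isotopies of $f$ and $g$ to the identity show that $\Psi(R')$ is Legendrian isotopic to $R'$. Divide $R'$ into four parts and let $\varepsilon\to0$.

- **$x\in I$, $y\in I'$.** This part is the straight strand through $c$, a diagonal of the rectangle. Its image is exactly the part of $U$ over $[\varepsilon,1-\varepsilon]^2$.
- **$x\in I$, $y\notin I'$.** This part lies in the middle branches of lower zigzags. Its levels stay in a fixed compact subset of $(0,\pi/2)$, while $f'\to\infty$ and $g'\le1$. On its image, $\varphi\to0$ and $|y|\le\varepsilon$. So the image converges in $\mathbb S$ to the lower endpoint of $A$.
- **$x\notin I$, $y\in I'$.** In the same way, on the image $\varphi\to3\pi/2$ and $|x|\le\varepsilon$. The image converges to the upper endpoint of $A$.
- **$x\notin I$, $y\notin I'$.** The image lies over $|x|,|y|\le\varepsilon$, as does the rest of $U$.

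This proves the claim.

Take a small Darboux ball about $A\cap U$ that meets $U$ in a standard arc. Shrink $A$ along itself into the interior of this ball, keeping it fixed near $U$. This extends to a contact isotopy supported away from $U$. Pulling the ball back gives a Darboux ball $B$ that contains $A$ in its interior and meets $U$ in a standard arc.

By the claim, $R'$ is Legendrian isotopic to a knot that agrees with $U$ outside a compact subset of $\operatorname{int}B$. Hence $R'\cong T\#U$ for a Legendrian knot $T$ in the standard $S^3$.

Since $U$ is unknotted, $T$ has the smooth type of $R$. Finally,
$$tb(T)=tb(R')-2=pq-(p+q-2)-2=pq-p-q=2g(T)-1.\qquad∎$$

## 4. A bound on destabilization after surgery

**Proposition 4.1.** *Let $Y_0=Y_1\#Z$, where $Y_1$ is tight and $Z$ is the tight $\#^k(S^1\times S^2)$. Let $K_0$ be a Legendrian knot in the summand $Z$, with a Seifert surface of genus $g\geq0$ in $Z$ and $tb(K_0)=2g-1$.*

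*Let $K^*\subset Y_0$ be Legendrian isotopic to $S_+^aS_-^bK_0$. Let $Y$ be obtained from $Y_0$ by Legendrian surgery on a link disjoint from $K^*$. If, in $Y$, the knot $K^*$ is Legendrian isotopic to $S_+^{a'}K'$ for some $K'$, then $a'\le a$.*

*Proof.* Suppose $a'>a$. Stabilizing $K^*$ further preserves the hypotheses and the difference $a'-a$. So we may assume $(a,b)=(\ell,\ell-1)$ with $\ell\ge2$.

Let $P_0$ be the result of Legendrian surgery on $K^*\#R_\ell\subset Y_0\#\mathbb S$. By (#) and Proposition 3.1,
$$P_0\cong(K_0\#S_+^\ell S_-^{\ell-1}R_\ell)(-1)\cong(K_0\#T_\ell\#U)(-1)\cong(K_0\#T_\ell)(+1).$$
The knot $K_0\#T_\ell$ lies in $Z$. It has a Seifert surface of genus $G=g+g(T_\ell)\ge1$, and its Thurston–Bennequin invariant is $2G-1$. By Lemma 2.1 and (C), $P_0$ is tight.

Let $P$ be the result of Legendrian surgery on $K^*\#R_\ell\subset Y\#\mathbb S$. Surgeries on disjoint links commute, so $P$ is obtained from $P_0$ by Legendrian surgery. By (W), $P$ is tight.

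On the other hand, in $Y\#\mathbb S$ we have
$$K^*\#R_\ell\cong K'\#S_+^{a'}R_\ell .$$
Since $a'\ge\ell+1$, this knot is loose by Proposition 3.1(2). So $P$ is overtwisted, a contradiction. ∎

## 5. The inequality for ribbon surfaces

### Reductions and bookkeeping

For an admissible surface put
$$\Delta(F)=tb(F)-rot(F)+\chi(F).$$
Reversing the orientation of $F$ changes only the sign of $rot$. So Theorem 3 amounts to $\Delta(F)\le0$ for all admissible $F$.

We may assume that $W$ is connected and that its handles are attached in order of index. By general position, $F$ can be pushed out of the part of $W$ formed by the concave collar and the 0- and 1-handles. The upper boundary of that part is connected, and it is tight by (C).

Thus, in §§5–6, we assume that **$W$ is the trace of Legendrian surgery on a possibly empty link $\Lambda$ in a connected tight manifold $(M,\xi)$.**

If $\partial F$ is changed inside a Darboux ball by a smooth isotopy or by attaching a band, then $tb(F)$ and $rot(F)$ change according to the usual front formulas. In particular:

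**(a)** A positive stabilization of $\partial F$ lowers $\Delta$ by 2. A negative stabilization preserves $\Delta$ and lowers $tb$ by 1.

**(b)** Two components of $\partial F$ can be joined by a band without changing $\Delta$. Bring two compatibly oriented cusps face to face, and replace them by two parallel strands. This raises $tb$ by 1, preserves $rot$, and lowers $\chi$ by 1.

A *proper isotopy* of a surface may move its boundary through arbitrary smooth links in the convex end.

**Lemma 5.1.** *Let $F_0,F_1$ be properly isotopic admissible surfaces in any Stein cobordism, with boundary knots $K_0,K_1$. Then there are $a_i,b_i\ge0$ such that $S_+^{a_0}S_-^{b_0}K_0$ and $S_+^{a_1}S_-^{b_1}K_1$ are Legendrian isotopic and*
$$\Delta(F_0)-2a_0=\Delta(F_1)-2a_1 .$$

*Proof.* The asserted relation is transitive, because stabilizations commute. Subdivide the isotopy and take Legendrian approximations at the subdivision times. This reduces us to the case where the boundary stays in one open solid torus $N$.

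Fix an orientation-preserving smooth embedding $N\subset\mathbb R^3$ and a trivialization of the contact planes over $N$. These define invariants $tb_N$ and $rot_N$ of Legendrian knots in $N$. The Euler numbers of the surface relative to the Seifert framing from $\mathbb R^3$ and to the chosen trivialization are constant during the isotopy. Hence
$$\Delta(F_i)-tb_N(K_i)+rot_N(K_i)$$
is independent of $i$. Now apply (FT) inside $N$, and compare $tb_N-rot_N$ of the two stabilized knots. ∎

Write $W=W'\cup(Y\times[0,1])$, where the second piece is a collar and $W'$ is a copy of $W$. Call $F$ *ribbon* if, after a proper isotopy:

- $F\cap W'$ consists of parallel copies of cocores of the 2-handles, with arbitrary orientations; and
- the collar coordinate is a Morse function on the rest of $F$ with no critical points of index 2.

**Proposition 5.2.** *Every admissible ribbon surface $F\subset W$ satisfies $\Delta(F)\le0$.*

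*Proof.* Attaching bands as in (b) preserves the ribbon property. So we may assume that $K=\partial F$ is a knot. Then $F$ is connected, of some genus $g$.

**Step 1: move $F$ into $M\times[0,1]$.** By the usual rearrangement of critical points, $F$ is obtained from cocores and small disks in $Y$ by attaching disjoint bands in $Y$ and pushing the result into $W$.

The parallel cocores are properly isotopic to pushed-in meridian disks of $\Lambda$ in $M$. By general position, the small disks and the bands can be taken to miss the surgery solid tori.

Hence $F$ is properly isotopic in $W$ to a surface $F^*\subset M\times[0,1]$ of the following form. There is an immersed surface $\Sigma\subset M\times\{1\}$ made of disjoint disks $D_1,\dots,D_r$ and disjoint bands $\beta_1,\dots,\beta_k$. The bands may pierce the interiors of the disks. The knot $K^*=\partial\Sigma$ misses the attaching region $N(\Lambda)$. The surface $F^*$ is the push-in of $\Sigma$, with the disks pushed deeper than the bands.

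**Step 2: introduce 1-handles.** On each band $\beta_i$ choose a small Darboux ball that misses $N(\Lambda)$, the disks and the other bands. In this ball take a $tb=-1$ unknot $O_i$ with spanning disk $E_i$. Isotope $\beta_i$ so that it passes once through $E_i$.

Make $K^*$ Legendrian by a $C^0$-small ambient isotopy supported away from $N(\Lambda)$ and the $O_i$. Carry $\Sigma$ and the $E_i$ along with it.

Push the $E_i$ into $M\times[0,1]$, deeper than the bands, and remove their tubular neighbourhoods. The resulting manifold $W_0$ contains $F^*$. It is $M\times[0,1]$ with $k$ one-handles attached, in dotted-circle notation.

Give its upper boundary $Y_0$ the contact structure obtained by contact $(+1)$-surgery on the $O_i$. By (S) and (C):

- $W_0$ is a Stein 1-handle cobordism, and $Y_0$ is tight;
- $Y$ is obtained from $Y_0$ by Legendrian surgery on a link disjoint from $K^*$, namely $\Lambda$ together with the surgery duals of the $O_i$.

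The number $\Delta(F^*)$ is the same in $W_0$ as in $W$. This is clear for $tb$ and $\chi$. For $rot$, note that $F^*$ is homotopic rel boundary in $W_0$ to $\Sigma$. This surface misses the $O_i$, and both determinant bundles restrict to $\xi$ over it.

**Step 3: identify the smooth pair $(W_0,F^*)$.** Cut $W_0$ along the cocore 3-balls of its 1-handles. The $i$-th ball meets $F^*$ in one unknotted arc, which cuts across $\beta_i$.

The cut-open manifold is $M\times[0,1]$. The cut-open surface consists of the pushed-in disks $D_j$ with half-bands attached. Retract the half-bands, dragging the feet of the 1-handles with them. We obtain $r$ disjoint boundary-parallel disks, with the feet centred on their boundaries.

So the cut-open pair is the boundary sum of $M\times[0,1]$ with $r$ copies of $(D^2\times D^2,D^2\times0)$, and all the feet lie on these copies. After regluing, the copies and the 1-handles form a tubular neighbourhood $F\times D^2$ of $F^*$. It is attached to the rest of $W_0$ along $r$ balls in $\partial(F\times D^2)$ that miss $\partial F\times0$. Enclosing these balls in a single such ball gives
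$$(W_0,F^*)\cong(W_1,\emptyset)\ \natural\ (F\times D^2,\,F\times0)$$
for some $W_1$.

Thus $Y_0=Y_1\#Z$, where $Z=\partial(F\times D^2)=\#^{2g}(S^1\times S^2)$. By (C), after an isotopy this is a contact connected sum of tight manifolds.

The knot $\partial F\times0\subset Z$ has a Seifert surface of genus $g$. It is the attaching circle in the standard handle diagram of a disk bundle over the closed surface of genus $g$. It has a Legendrian representative $K_0$ with
$$tb(K_0)=2g-1,\qquad rot(K_0)=0,$$
namely the attaching circle in Gompf's Stein diagram of the cotangent disk bundle [Go], [GS, §11.2]. Here we use that the tight structure on $Z$ is unique up to isotopy.

Therefore $F^*$ is properly isotopic in $W_0$ to a surface $F_0\subset F\times D^2$ with boundary $K_0$. Since $H_2(F\times D^2)=0$, its invariants are those of $K_0$. Hence $\Delta(F_0)=0$.

**Step 4: compare stabilizations.** Apply Lemma 5.1 to $F^*$ and $F_0$ in $W_0$, and to $F^*$ and $F$ in $W$. After further stabilization we can use the same stabilization of $K^*$ in both conclusions. We get
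$$S_+^uS_-^vK^*\cong S_+^aS_-^bK_0\ \text{ in }Y_0,\qquad \Delta(F^*)-2u=-2a,$$
$$S_+^uS_-^vK^*\cong S_+^{a'}S_-^{b'}K\ \text{ in }Y,\qquad \Delta(F^*)-2u=\Delta(F)-2a'.$$
So $\Delta(F)=2(a'-a)$. Proposition 4.1, applied to $S_+^uS_-^vK^*$, gives $a'\le a$. ∎

## 6. Removing the maxima: proof of Theorem 3

Let $F\subset W$ be admissible. By (a) and (b), we may assume that $K=\partial F$ is a knot and that $tb(F)\le0$.

Make $F$ transverse to the cores of the 2-handles, extended down to the concave end. Take $W'$ to be a thin neighbourhood of the union of that end and these cores. Then $F\cap W'$ consists of parallel cocores. Make the collar coordinate Morse on the rest of $F$, and let $\mu$ be its number of interior local maxima. By Proposition 5.2 we may assume $\mu\ge1$.

**Puncturing.** Generically, the vertical arc above each maximum misses $F$. Push each maximum along this arc and out through $Y$. This produces a connected ribbon surface $F^\circ$, which is $F$ with $\mu$ disks removed.

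Its new boundary components are small unknots $C_1,\dots,C_\mu$. We take them to be $tb=-1$ Legendrian unknots in disjoint Darboux balls that miss $K$. Then
$$tb(F^\circ)=tb(F)-\mu,\qquad rot(F^\circ)=rot(F),\qquad \Delta(F^\circ)=\Delta(F)-2\mu. \tag{6.1}$$

**An embedded cover.** Fix $n\ge2$. View the normal bundle $\nu$ of $F^\circ$ as a complex line bundle. Since $F^\circ$ is connected, $\nu^{\otimes n}$ has a unit section with any prescribed boundary winding numbers, relative to the contact framings, whose sum is $-n\,tb(F^\circ)$. Choose a section $\sigma$ with winding numbers
$$w_0=\mu-n\,tb(F)>0\ \text{ on }K,\qquad w_i=n-1>0\ \text{ on }C_i .$$
These have the required sum by (6.1). Take $\sigma$ to be constant over each cocore in $F^\circ$.

In a tubular neighbourhood of $F^\circ$ define
$$F_n=\{v\in\nu: v^{\otimes n}=\varepsilon^n\sigma\}.$$
This is an embedded surface and an unbranched $n$-fold cover of $F^\circ$. In particular it has no closed components.

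The surface $F_n$ meets $W'$ in parallel cocores. As $\varepsilon\to0$, its inclusion converges in $C^2$ to the covering map onto $F^\circ$. So for small $\varepsilon$ its critical points in the collar are non-degenerate of index 0 or 1. Thus $F_n$ is ribbon.

Near a boundary component with winding number $w>0$, the link $\partial F_n$ is the positive $(n,w)$-torus braid relative to the contact framing. In a standard neighbourhood in $J^1(\mathbb R/2\pi\mathbb Z)$, realize this braid as the 1-jet of the multivalued function
$$z=\varepsilon\cos\frac{w\theta+2\pi j}{n},\qquad j=0,\dots,n-1.$$
This is an embedded Legendrian link that is $C^1$-close to a cover of the zero section. Its contact framing and tangent field are homotopic to the pull-backs of those of the zero section. Therefore $tb$, $rot$ and $\chi$ are all multiplied by $n$, and
$$\Delta(F_n)=n\Delta(F)-2n\mu. \tag{6.2}$$

**Improving the small boundary components.** The contact framing of $C_i$ is $-1$. So the part of $\partial F_n$ near $C_i$ is the $(n,-1)$-cable of $C_i$ relative to the Seifert framing. This is a single unknot, with
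$$tb=-n^2+(n-1)^2=1-2n,\qquad rot=0 .$$
By a smooth isotopy inside its Darboux ball, replace it with a $tb=-1$ unknot. This raises $\Delta$ by $2n-2$, and the surface remains ribbon.

Do this for every $i$. Then (6.2) and Proposition 5.2 give
$$0\ \ge\ n\Delta(F)-2n\mu+\mu(2n-2)=n\Delta(F)-2\mu .$$
The number $\mu$ does not depend on $n$. Letting $n\to\infty$ gives $\Delta(F)\le0$. This proves Theorem 3, and with it Corollary 4. ∎

## 7. Distinguishing contact structures

### Proof of Theorem 2

Say $J_2$ induces a tight structure on $M$. By Gray's theorem, after an isotopy supported in a collar of $Y$, both structures induce the same contact structure on $Y$. Their $\mathrm{Spin}^c$ structures are then identified along $Y$, and have a relative difference class $\delta_Y\in H^2(W,Y)$.

Let $D$ be the cocore of a 2-handle of $J_1$. It is a Lagrangian disk with Legendrian boundary, so $tb(D)=-1$ and $rot_{J_1}(D)=0$.

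The disk $D$ is also admissible for $J_2$, with the same value of $tb$. Theorem 3 gives $-1+|rot_{J_2}(D)|\le-1$. Hence
$$2\langle\delta_Y,D\rangle=rot_{J_1}(D)-rot_{J_2}(D)=0.$$

Turned upside down, $W$ is built on $Y$ using only handles of index at least 2, and these disks are the cores of its 2-handles. So a class in $H^2(W,Y)$ is determined by its values on them. Thus
$$\delta_Y=0, \tag{7.1}$$
and in particular the two $\mathrm{Spin}^c$ structures are isomorphic. ∎

### Proof of Theorem 1

Identify the two surgery traces with one manifold $W$, using the framed isotopy from $L_1$ to $L_2$ in a neighbourhood of $L$. Let $J_1,J_2$ be the two Stein structures, and let $Y$ be the upper boundary. The structures agree near $M$, so their $\mathrm{Spin}^c$ structures have a difference class
$$\delta_M\in H^2(W,M)\cong\mathbb Z^m.$$

Extend the core of the $j$-th handle by an annulus to $K^j\subset M$. On this disk, the Chern number of $J_i$ relative to the tangent field of $K^j$ is the change in rotation number under the stabilizations, namely $2p_i^j-s^j$. See [Go, Proposition 2.3] and [Wu, §3]. Relative Chern classes differ by twice the difference class, and $\mathbb Z^m$ is torsion-free. Therefore
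$$\delta_M=(p_1^j-p_2^j)_j .$$
In these coordinates, the connecting map $H^1(M)\to H^2(W,M)$ is $h\mapsto(\langle h,[K^j]\rangle)_j$, up to an overall sign that we absorb into $h$.

**Existence of $h$.** Suppose that $\xi_1$ and $\xi_2$ are isotopic. As in the proof of Theorem 2, arrange that $J_1$ and $J_2$ also agree along $Y$. We then have a difference class $\delta\in H^2(W,\partial W)$ that maps to $\delta_M$ and to $\delta_Y$. By (7.1) and the exact sequence
$$H^1(M)\xrightarrow{\ \partial\ }H^2(W,\partial W)\to H^2(W,Y),$$
we have $\delta=\partial h$ for some $h\in H^1(M)$. Mapping to $H^2(W,M)$ gives $p_1^j-p_2^j=\langle h,[K^j]\rangle$ for all $j$.

**The cup product.** The positive spinor bundle of each $J_i$ has a canonical nowhere-zero section, and these sections agree on $\partial W$. So both relative second Chern numbers vanish.

The two bundles differ by tensoring with a line bundle of relative Chern class $\delta$. Hence
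$$\delta\smile c_1(J_2)+\delta^2=0.$$
Since $\delta=\partial h$ maps to zero in $H^2(W)$, we have $\delta^2=0$. The remaining term evaluates to $\pm\langle h\smile c_1(\xi),[M]\rangle$. Thus $h\smile c_1(\xi)=0$.

**Weak fillings.** Let $X$ be a weak filling of $(M,\xi)$. Wu shows that if $\xi_1$ and $\xi_2$ are isotopic, then the two canonical $\mathrm{Spin}^c$ structures on $X\cup W$ are isomorphic [Wu, proof of Theorem 1.4(1)].

These structures agree on $X$, and their relative difference in $H^2(X\cup W,X)\cong H^2(W,M)$ is $\delta_M$. So $\delta_M$ comes from a class in $H^1(X)$. Take $h$ to be its restriction to $M$. Then $h\smile c_1(\xi)$ extends over $X$, and therefore vanishes.

**The converse.** Let $\xi$ be overtwisted. In a Darboux ball disjoint from an overtwisted disk, take a right-handed trefoil $K$ with $tb=1$ and $rot=0$. The knots $S_\pm K$ have $tb=0$ and $rot=\pm1$.

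Legendrian surgeries on them give $\xi\#\eta_\pm$, where $\eta_\pm$ are contact structures on the same integral homology sphere. The Stein fillings of $\eta_\pm$ are the same smooth manifold, and both have $c_1^2=-1$. So $\eta_+$ and $\eta_-$ are homotopic as plane fields [Go, §4].

The structures $\xi\#\eta_\pm$ are thus homotopic and overtwisted, hence isotopic [El1]. But $p_1-p_2=1$, while $\langle h,[K]\rangle=0$ for every $h$. ∎

### Proof of Corollary 5

By (S), there is a Stein cobordism from $K(+1)$ to the standard $S^3$ with one 2-handle, whose cocore is bounded by $K$.

Let $K'$ be a Legendrian knot smoothly isotopic to $K$. Move the boundary of the cocore to $K'$. The resulting disk has $tb=-1+tb(K')-tb(K)$ and $rot=rot(K')-rot(K)$. Theorem 3 gives
$$tb(K')+|rot(K')-rot(K)|\le tb(K).$$
So $tb(K)$ is maximal.

Now let $K'$ be the image of $K$ under the rotation $(x,y,z)\mapsto(x,-y,-z)$ of $(\mathbb R^3,\ker(dz-y\,dx))$. It has the same oriented smooth type, the same $tb$, and the opposite rotation number. The inequality forces $rot(K)=0$. ∎
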